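\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\sg}{\mathsf g}
\newcommand{\Ao}{\mathring A}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Weak localization and the scaling law for the conductivity of unitary random band matrices in two dimensions}
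\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study unitary random band matrices on $\Z^2$ with band width $W$, in which every site carries an independent $m\times m$ matrix from the circular orthogonal or symplectic ensemble, with $m$ a small power of $W$. Let $g_0\asymp mW^2$ be the classical conductivity. In the orthogonal class, we prove that the Landauer conductivity at length $L$ is asymptotic to $g_0-\pi^{-1}\log L$ as $W\to\infty$, up to the predicted localization length $\exp((\pi-o(1))g_0)$. In the symplectic class, it is asymptotic to $g_0+\pi^{-1}\log L$ up to $L=\exp(W^D)$, for any fixed $D$. This establishes, for this model, the logarithmic law of the scaling theory of localization with its exact constant. The main tool is an exact $T$-equation whose self-energy has a sum zero property.
\end{abstract}

\tableofcontents

\section{Introduction}

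The scaling theory of Abrahams, Anderson, Licciardello and Ramakrishnan \cite{AALR} describes a disordered conductor by its conductivity $\sg(L)$ at length $L$. Dimension two is critical. There it is predicted \cite{AALR,GLK,HLN} that, in units of $e^2/h$ and as long as $\sg$ is large,
\begin{equation}\label{law}
\sg(L)\approx g_0-\frac{\kappa}{\pi}\log L .
\end{equation}
Here $\kappa=1$ in the orthogonal class (\emph{weak localization}) and $\kappa=-1$ in the symplectic class (\emph{weak antilocalization}). For $\kappa=1$, this law is the origin of the conjecture that the localization length is $\exp((\pi+o(1))g_0)$. See \cite{LR} for a review.

The rigorous theory has mostly treated scales on which quantum corrections are negligible. Yang, Yau and Yin \cite{YYY1,YYY2} proved quantum diffusion for Hermitian band matrices with $W\ge L^\e$ in dimensions $d\ge8$. Delocalization was then proved for $W\ge L^{1/2+\e}$ when $d=1$ \cite{YY} and for $W\ge L^\e$ when $d=2$ \cite{DYYY}. The work closest to ours is that of Lai and Yang \cite{LY}, who give exponential lower bounds on the localization length of two-dimensional band matrices. In the other direction, pure point spectrum for the two-dimensional Anderson model is the subject of the preprint \cite{OAI}. To our knowledge, neither \eqref{law} nor the constant in the exponent had been established in any model. We prove \eqref{law} on scales where the logarithm cancels almost all of $g_0$ (for $\kappa=1$) or is far larger than $g_0$ (for $\kappa=-1$).

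\subsection{The model and the scaling law}

\begin{assumption}[Random band matrix]\label{assU}
Fix $\kappa=\pm1$ and $c_0>0$, and let $W^{c_0}\le m\le W^{1/20}$. If $\kappa=1$, let $\mathsf J$ be the $m\times m$ identity. If $\kappa=-1$, let $m$ be even and let $\mathsf J$ be the standard symplectic matrix. A \emph{Haar closing} is a matrix $V\mathsf JV^T$ with $V$ Haar distributed on $U(m)$. The model is the unitary operator $\Phi U_0$ on $\ell^2(\Z^2)\otimes\C^m$, where $\Phi=\bigoplus_x\Phi_x$ consists of independent Haar closings and $(U_0)_{xy}=u(x-y)\mathsf J$.
\end{assumption}

\begin{assumption}[Hopping profile]\label{assu}
Convolution by $u$ is unitary, and $u$ is invariant under rotation by $\pi/2$. For some constants $c,C>0$, the probability distribution $P=|u|^2$ satisfies
\[
\max_xP(x)\le W^{-1},\qquad \sum_xP(x)e^{|x|/W}\le C,\qquad 1-\widehat P(\xi)\ge c\min(1,W^2|\xi|^2)\ \text{ on }[-\pi,\pi]^2 .
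\]
The classical conductivity is $g_0:=\frac m4\sum_x|x|^2P(x)\asymp mW^2$.
\end{assumption}

An example is the kicked rotor symbol $\widehat u(p)=\exp(\ii W(\cos p_1+\cos p_2))$. Here $u$ is a product of Bessel functions, $\widehat P(\xi)=\prod_iJ_0(2W\sin(\xi_i/2))$, and $g_0=mW^2/4$.

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Our sample is the annulus $\mathbb A=\{L<|x|\le2L\}$, and the other sites are ideal leads. The scattering matrix $S$ is the restriction of $U_0(1-\Phi\mathbf 1_{\mathbb A}U_0)^{-1}$ to the leads. The conductivity is the Landauer conductance times the usual geometric factor:
\[
\sg(L):=\frac{\log2}{2\pi}\,\big\|\mathbf 1_{|x|\le L}\,S\,\mathbf 1_{|x|>2L}\big\|_2^2 .
\]

\begin{theorem}[Scaling law]\label{main}
Suppose Assumptions \ref{assU} and \ref{assu} hold. Fix $\e>0$ and $D\ge3$, and let
\begin{equation}\label{range}
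(\log W)^4\le\log L\le\begin{cases}(1-\e)\pi g_0,&\kappa=1,\\ W^D,&\kappa=-1.\end{cases}
\end{equation}
Then, as $W\to\infty$ and uniformly in this range,
\[
\frac{\sg(L)}{g_0-\kappa\pi^{-1}\log L}\longrightarrow1\qquad\text{in probability.}
\]
\end{theorem}

In the orthogonal class, the conductivity therefore falls to the fraction $\e$ of its classical value at $\log L=(1-\e+o(1))\pi g_0$. In the symplectic class, the sample still conducts at lengths beyond $\exp(g_0^D)$ for every $D$. We do not prove exponential localization past the range \eqref{range} for $\kappa=1$, nor conduction at all lengths for $\kappa=-1$. The proof needs $m$ to be large.

As in \cite{YYY1,YYY2}, squared amplitudes, or $T$-variables, obey a diffusion equation corrected by a \emph{self-energy}. A \emph{sum zero property} of the self-energy ensures that it only renormalizes the diffusion constant. Those papers construct the self-energy by a graphical expansion, and its total effect in high dimensions is small. We construct it exactly, by revealing the disorder one site at a time. In two dimensions every scale contributes equally to it, so we must repeat the renormalization over a diverging number of scales.

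Section \ref{sec:tools} introduces our tools. Section \ref{sec:main} reduces the renormalization to two lemmas and explains the ideas. Sections \ref{sec:T} and \ref{sec:loc} contain the $T$-equation and the locality estimates. The two lemmas are proved in Sections \ref{sec:step} and \ref{sec:ren}, and Theorem \ref{main} is proved in Section \ref{sec:final}.

\section{Network tools}\label{sec:tools}

We use the parameters
\[
\vt=\log W,\quad M=\lceil e^{\vt^3}\rceil,\quad t=\log M,\quad \Lambda=\vt^{3.25},\quad R=e^{\vt^{2.9}},\quad \omega=e^{W^{2D}} .
\]
Thus $\Lambda=m^{o(1)}$, $W=R^{o(1)}$, $R=M^{o(1)}$ and $M=e^{o(\Lambda)}$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $e^{-K\Lambda}$, for every fixed $K$ and large $W$. A quantity is \emph{negligible} if it is $O(M^{-K})$ for every $K$. Negligible errors are often omitted. We write $a\lesssim b$ for $a\le Cb$, and $a\prec b$ for $a\le\Lambda^Cb$. The letter $g$ denotes a number with $mW^2\lesssim g\le W^{D+1}$, and $\ell=\sqrt{g/m}$. For a symmetric bilinear form we write $\cE(f)=\cE(f,f)$.

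\subsection{Ports and closings}

A \emph{network} is a unitary $U=\kappa U^T$ on $\bigoplus_{a\in I}\C^m\oplus\mathcal H$. The elements of the finite set $I$ are \emph{ports}. We treat $\mathcal H$ as one more block, the \emph{exterior}. A real function $f$ on $I$ acts by multiplication, with value $0$ on the exterior. Define the $T$-variables, the Dirichlet form and the local energy by
\[
T_{ab}=\tfrac1m\|U_{ab}\|_2^2,\qquad \cE(f)=\tfrac m2\sum_{a,b}T_{ab}(f_a-f_b)^2,\qquad \Gamma_a(f)=m\sum_bT_{ab}(f_a-f_b)^2 .
\]
With $A^f=UfU^*-f$ we have $\cE(f,h)=-\tr hA^f$ and $\Gamma_a(f)=\|A^f_{a\cdot}\|_2^2$. Let $\Ao^f_a$ be the traceless part of $A^f_{aa}$. None of these objects changes if one constant is added to $f$ on all blocks. For $\cA\subset I$, the \emph{trace} $\cE_\cA(f)$ is the minimum of $\cE$ over all extensions of a function $f$ on $\cA$.

To \emph{close} a port $c$ with a matrix $\Phi$ means to pass to the network
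\begin{equation}\label{close}
U'=U+U_{\cdot c}XU_{c\cdot},\qquad X=\Phi(1-r\Phi)^{-1},\qquad r=U_{cc},
\end{equation}
on the other blocks. Closings commute. If the constant is chosen so that $f_c=0$, then
\begin{equation}\label{Aclose}
A'_{ab}=A_{ab}+U_{ac}XA_{cb}+A_{ac}X^*U_{bc}^*+U_{ac}XA_{cc}X^*U_{bc}^* .
\end{equation}
Suppose a set $B$ is closed by independent Haar closings. Multiplying all of them by $z$ makes $U'-U$ a bounded analytic function of $|z|<1$ that vanishes at $0$. Since $U$ and $U'$ are unitary, we get
\begin{equation}\label{hardy}
\E(U'-U)=0,\qquad \E\|(U'-U)_{a\cdot}\|_2^2=\|U_{aB}\|_2^2 .
\end{equation}

Let $\beta=\kappa\beta^T$ be a strict contraction in the block $(c,c)$. Attaching the \emph{barrier} $\beta$ means passing to
\begin{equation}\label{barrier}
U'=-\beta^*+(1-\beta^*\beta)^{1/2}U(1-\beta U)^{-1}(1-\beta\beta^*)^{1/2}.
\end{equation}
For $\beta=r^*$ this gives $U'_{cc}=0$. Closing $c$ in $U'$ with $\Phi'$ is the same as closing it in $U$ with
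\[
\mathfrak m_\beta(\Phi')=\beta+(1-\beta\beta^*)^{1/2}\Phi'(1+\beta^*\Phi')^{-1}(1-\beta^*\beta)^{1/2}.
\]
This map is $O(\|\beta\|)$-close to the identity in $C^1$, on a manifold of dimension at most $m^2$. So if $m^2\|\beta\|=o(1)$, it sends the Haar law to a law with density $\rho_\beta\le2$. This density is the Poisson kernel of \cite{Bee}.

\subsection{The diffusive kernel}

Let $\Delta\ge0$ be the Laplacian of $\Z^2$, with symbol $\lambda(\xi)$. Our reference form and its traces are
\begin{equation}\label{ref}
\cL(f)=\min_v\big(g\|\nabla v\|^2+m\|f-v\|^2\big),\qquad \cL_\cA=m(1-\Theta_\cA),\qquad \Theta_\cA=m(g\Delta+m\mathbf 1_\cA)^{-1}\big|_\cA .
\end{equation}
A \emph{net} is a set $\cN=\{a(x):x\in\Z^2\}$ with $|a(x)-Mx|\le M^{3/4}$.

\begin{lemma}\label{kernel}
(i) The restriction of $\cL$ to functions supported in a set of diameter at most $M^3$ has inverse $\lesssim m^{-1}+K$, where $K\ge0$ and $K_{aa}\lesssim t/g$. In particular $\|f\|_\infty^2\lesssim\cL(f)/m$ for such functions.

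(ii) If $\cA$ contains a net, then $g\Delta+m\mathbf 1_\cA\gtrsim mM^{-2}$ and
\[
(g\Delta+m\mathbf 1_\cA)^{-1}(a,b)\lesssim\frac1g\log\Big(2+\frac{M\ell}{1+|a-b|}\Big)e^{-c|a-b|/(M\ell)} .
\]

(iii) If $f$ is supported in a ball of radius $50R$ and $f^\sharp(a(x))=f(x)$, then $\cL_\cN(f^\sharp)=(1+O(tm/g))\cL(f)$.
\end{lemma}

\begin{proof}
In (i) we have $\cL\gtrsim\cL+M^{-6}$, so we can take $K=(g\Delta+M^{-6})^{-1}$.

On a square of side $M$ containing $a$, the two-dimensional Sobolev inequality gives
\begin{equation}\label{sob}
M^{-2}\|v-v(a)\|^2\lesssim t\|\nabla v\|^2 .
\end{equation}
As $tm\ll g$, this gives the gap in (ii). The heat kernel of $\Delta+(m/g)\mathbf 1_\cA$ at time $s$ is thus bounded both by the free heat kernel and by $Cs^{-1}e^{-cs/(M\ell)^2}$. Integrating the geometric mean of the two bounds proves (ii).

For (iii), the charges $q=\cL_\cN f^\sharp$ and $q'=\cL f$ have sum zero, and they are negligible outside $O(R^2)$ points. Let $\mathfrak a(x)=\frac1{2\pi}\log|x|+\mathrm{const}+O(|x|^{-2})$ be the potential kernel of $\Delta$. On such charges, the two forms have inverses $m^{-1}-g^{-1}\mathfrak a(a(x)-a(y))$ and $m^{-1}-g^{-1}\mathfrak a(x-y)$. Modulo a constant kernel, these differ by an operator of norm $O(t/g)$. So the two energies differ by $O(t/g)\|q\|\|q'\|$. Finally $\|q\|^2\le m\cL_\cN(f^\sharp)$ and $\|q'\|^2\le m\cL(f)$.
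\end{proof}

\subsection{Probabilistic inputs}

We use the following known facts, together with the scalar Hoeffding and Bernstein inequalities.

\begin{itemize}
\item[(P1)] \emph{Matrix Freedman inequality} \cite{Tr}. Let $Y$ be a $d_1\times d_2$ matrix martingale starting at $0$. Suppose its jumps have norm at most $b$ and its row and column predictable variations have norm at most $v$. Then $\mathbb P(\sup\|Y\|\ge u)\le(d_1+d_2)\exp(-u^2/(2v+2bu/3))$. For a continuous symmetric $d\times d$ martingale and $\alpha>0$, the underlying supermartingale shows that $\alpha Y\le\frac12\alpha^2\langle Y\rangle+u$ at all times, with probability at least $1-de^{-u}$. The continuous time versions follow by discretization.
\item[(P2)] If $F$ is $1$-Lipschitz on $(U(m),\|\cdot\|_2)$, then $\mathbb P(|F-\E F|\ge u)\le2e^{-cmu^2}$ \cite{MM}.
\item[(P3)] If $F$ changes by at most $1$ under perturbations of rank two, then $\mathbb P(|F-\E F|\ge u)\le2e^{-cu^2/m}$. This is McDiarmid's inequality, since a Haar unitary is a product of $m$ independent complex reflections \cite{BHNY}.
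\end{itemize}

\section{Main results}\label{sec:main}

\subsection{Networks of level $k$}

At level $k$ there is one open port for each label $x\in\Z^2$. It sits at a site within $2M^{k-1/4}$ of $M^kx$, and it carries some barriers. Distances between ports always refer to their labels. Every other site $y$ is closed with $\Phi_y$. At a port we have $\Phi_y=\mathfrak m_y(\Phi'_y)$, where $\mathfrak m_y$ is the composition of the maps of its barriers. We maintain the following property:
\begin{equation}\label{fresh}
\text{given the information $\cF_k$ revealed so far, the $\Phi'_y$ are independent Haar closings.}
\end{equation}
At level $0$ all sites are ports and there are no barriers.

Put $Z^k_y=\mathfrak m_y(0)$ at ports and $Z^k_y=\Phi_y$ elsewhere. Rotating all $\Phi'_y$ by a common phase shows that
\begin{equation}\label{meanvalue}
\E[\varphi(\Phi)\mid\cF_k]=\varphi(Z^k)
\end{equation}
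for every function $\varphi$ of finitely many contractions that is holomorphic up to the boundary.

For a block diagonal contraction $Z$, define the Green's function $G[Z]=U_0(1-ZU_0)^{-1}$. It satisfies
\begin{equation}\label{resolvent}
G[Z']-G[Z]=G[Z](Z'-Z)G[Z'],\qquad G^T=\kappa G .
\end{equation}
For a finite set $Q$ of sites, the \emph{network of level $k$ in $Q$} is obtained from $U_0$ by applying only the closings and barriers in $Q$. We write $G^{k,Q}=G[Z^k\mathbf 1_Q]$. The off-diagonal blocks of this network are blocks of $G^{k,Q}$ multiplied on both sides by contractions. Let $Q_k(x)$ be the ball of sites with center $M^kx$ and radius $1000RM^k$.

In the network of level $k$ in $Q_k(0)$, let $z_i(b)=b_i\mathbf 1_{|b|\le2R}$ be the truncated coordinate functions. Define
\begin{equation}\label{gk}
g_k=\tfrac14\,\E\sum_{i=1,2}\Gamma_0(z_i),\qquad \chi_k=\tfrac12\,\E\sum_{i=1,2}\|\Ao^{z_i}_0\|_2^2\qquad(k\ge1).
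\end{equation}
We measure the quality of a network by the parameters
\[
p_j=\max\big(m^{-\frac{j-1}{200}},\,m^{1.01}g^{-1}\big),\qquad
\delta_j=\max\big(\min(m^{-\frac1{40}},m^{-\frac{j+3}{400}}),\,m^{-\frac15}g^{-\frac12}\big).
\]
Let $j_0=2001$, so that $p_{j_0}=m^{-10}$. Fix $J=J(c_0,D)$ so that both maxima equal their second entries for $j\ge J-1$. Let $\e_k=\omega^{Wk}e^{-W^{5D}}$. We only consider $k\le W^D$.

\begin{definition}[Classes]\label{class}
Let $k\ge1$, $1\le j\le J$ and $g=g_{k-1}$. A label $x$ has \emph{class $j$} at level $k$ if the network of level $k$ in $Q=Q_k(x)$ has the following properties, where $B=B(x,50R)$.
\begin{itemize}
\item[(a)] For each site $y$ within $100RM^k$ of $M^kx$, we have $\sum_{|y'-y|\ge RM^k}\|G^{k,Q}_{yy'}\|_2^2\le\e_k^2$.
\item[(b)] For $f$ supported in $B$, we have $|\cE(f)-\cL(f)|\le\delta_j\cL(f)$ and $\sum_{a\in B}\|\Ao^f_a\|_2^2\le m^{3/2}\delta_j^2\cL(f)$.
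\item[(c)] For $a,b\in B$, we have $\|U_{ab}\|^2\le p_j$.
\item[(d)] If $j=J$, then $T_{ab}\le\vt^{3/2}mg^{-1}\mathbf 1_{|a-b|\le W\ell}+m^{1/2}g^{-1}$ for distinct $a,b\in B$.
\end{itemize}
Every label has class $0$, and class $J+1$ means class $J$.
\end{definition}

\begin{definition}[Passage to level $k+1$]\label{select}
For $k=0$ put $a(x)=Mx$. For $k\ge1$, a port $a$ is a \emph{candidate} for $x$ if $0<|a-Mx|\le M^{3/4}$ and all labels within $M^{1/2}$ of $a$ have class $j_0$. Put $\beta=U_{aa}^*$, computed in $Q_k(a)$. Test the candidates in a uniformly random order, accepting $a$ with probability $M^{-1}\rho_\beta(\Phi'_a)$. Let $a(x)$ be the first accepted candidate, and attach the barrier $\beta$ to it. If none is accepted, put $a(x)=Mx$. Finally, reveal $\Phi'$ at all ports outside the net $\cN=\{a(x)\}$, close these ports, and give $a(x)$ the label $x$.
\end{definition}

An accepted closing has density $\rho_\beta$, so \eqref{fresh} is preserved. By induction, $Z^k_y$ depends only on the variables within $M^k$ of $y$. The classes of labels more than $3000R$ apart are therefore independent. At each level, the law is invariant under translations of the labels and under rotation by $\pi/2$.

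A rejected closing has density $1+O(M^{-1})$. In a region of diameter $M^{9/8}$ there are $O(M^{7/4})$ such closings, so their joint density is within $O(M^{-1/8})$ of $1$ in $L^2$. \emph{We therefore treat them as Haar closings.} By the Cauchy--Schwarz inequality, this does not affect statements that hold w.o.p. It changes the expectation of a quantity bounded by $M^{o(1)}$ by at most $M^{-1/9}$.

\subsection{Main results}

In the next two lemmas we assume $mW^2\lesssim g_{k-1}\le W^{D+1}$.

\begin{lemma}[Improvement of the class]\label{step}
At level $1$, each label has class $j_0$ w.o.p. Let $k\ge1$ and $0\le j\le J$, and suppose that class $\max(j,j_0)$ has probability at least $1-e^{-\Lambda/2}$ at level $k$. If $j=0$, suppose this for class $J$. Then the following implication holds w.o.p. Assume that the level $k$ labels within $1001RM$ of $Mx$ all have class $j$. Assume also that, outside one ball of radius $3000R$, they have class $j_0$ (class $J$ if $j=0$). Then $x$ has class $j+1$ at level $k+1$.
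\end{lemma}

\begin{lemma}[Self-energy renormalization]\label{renorm}
If class $J$ has probability at least $1-e^{-\Lambda}$ at level $k$, then
\[
\Big(g_{k+1}-\frac{\kappa\chi_{k+1}}m\Big)-\Big(g_k-\frac{\kappa\chi_k}m\Big)=-(1+o(1))\frac{\kappa t}\pi .
\]
\end{lemma}

\begin{theorem}\label{flow}
Suppose $M^k$ is at most the upper limit for $L$ in \eqref{range}, and $k\ge J$. Then class $J$ has probability at least $1-e^{-\Lambda}$ at level $k$, and $g_k=(1+o(1))(g_0-\kappa kt/\pi)$.
\end{theorem}

\begin{proof}
We argue by induction. For $k\le2J$, Lemma \ref{step} and a union bound give class $\min(j_0+k-1,J)$ w.o.p., and Lemma \ref{means} gives $g_k=(1+o(1))g_0$.

Suppose the probability bound holds at levels $k,\dots,k+J-1$. A label of level $k+J$ depends on at most $M^{2J+1}$ labels of level $k$. By independence, those not of class $J$ lie in one ball of radius $3000R$, except with probability $M^{4J+2}e^{-2\Lambda}$. Apply Lemma \ref{step}. At the next level, w.o.p., all relevant labels have class $1$, and those outside one ball of radius $3000R$ have class $J$. Each further step raises the class in the exceptional ball by one. After $J$ steps there is no exception. The total failure probability is less than $e^{-\Lambda}$.

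The formula for $g_k$ follows by summing Lemma \ref{renorm}, since $\chi_k/m\lesssim m^{0.1}$ by Lemma \ref{means}. It also keeps $g_k$ in the required range.
\end{proof}

\subsection{Main ideas}

Closing a port changes $\cE$ by the star--mesh transformation of electrical networks, plus a correction. Unitarity forces the correction to vanish on constants. This sum zero property lets us bound it by the local energy $\Gamma_c$. The sum of all corrections, which is the self-energy, is then small \emph{relative to $\cE$}, although $M$ exceeds every power of $W$.

The sample is too large for a union bound, so arbitrary local defects do occur. Closing the ports in a defect cannot spoil the conductances around it, because the positive drift of these conductances dominates their noise. The resulting network still has small resistances, and this is enough to recover class $1$. The barriers in Definition \ref{select} stop the reflection $U_{aa}$ from accumulating over the levels.

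Finally, the mean of the correction at $c$ is about $-\kappa\|\Ao_c\|_2^2/m$. The blocks $\Ao_a$ are created by closing other ports, at a rate that we compute by Fourier analysis. This gives the constant $1/\pi$.

Several ingredients are borrowed. Random elimination of a Laplacian, controlled by a matrix martingale, is due to Kyng and Sachdeva \cite{KS}. Effective resistances control fluctuations in the work of Disertori, Spencer and Zirnbauer \cite{DSZ}. The induction with one defect per scale follows Fr\"ohlich and Spencer \cite{FS}. The wire in Section \ref{sec:wire} is that of Dorokhov, Mello, Pereyra and Kumar; see \cite{Bee}.

\section{The $T$-equation}\label{sec:T}

Fix a network with $|I|\le M^7$ and a subset $\cC\subset I$. Each port of $\cC$ is closed by a Haar closing at an independent exponential time of mean one. This is finished by time $\Lambda^2$ w.o.p. Let $\cC_\tau$ be the part of $\cC$ that is open at time $\tau$, and let $\cA_\tau$ be the set of all open ports.

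Suppose $c$ is about to be closed. Extend a function $f$ to $c$ by minimizing $\cE$, so that $\tr A^f_{cc}=0$. For a block diagonal Hermitian matrix $Y$ on the other blocks, put
\[
\Sigma_c(f,Y)=-\tr Y\big((A^f)'-A^f\big).
\]
Both $A^f$ and $(A^f)'$ have trace zero. Hence we have the \emph{sum zero property}
\begin{equation}\label{sumzero}
\Sigma_c(1,Y)=\Sigma_c(f,1)=0 .
\end{equation}
The \emph{self-energy} $\Sigma_\tau$ is the sum of $\Sigma_c$ over the ports closed by time $\tau$. One closing turns $\cE$ into its trace plus $\Sigma_c$, and $\Sigma_c$ does not involve the values at closed ports. By induction we obtain the exact $T$-equation
\begin{equation}\label{Teq}
\cE_\tau=(\cE_0+\Sigma_\tau)_{\cA_\tau},\qquad \tr YA^f(\tau)=\tr YA^{\hat f}(0)-\Sigma_\tau(\hat f,Y),
\end{equation}
where $\hat f$ is the minimizing extension of $f$. In the estimates below we use \eqref{sumzero} to make the minimizing value at $c$ equal to zero.

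\subsection{Networks with small resistances}\label{sec:wire}

Let $B_s=\kappa B_s^T$ be a complex Brownian matrix in the block $(c,c)$, with $\dd B_{ij}\dd\overline B_{kl}=(\delta_{ik}\delta_{jl}+\kappa\delta_{il}\delta_{jk})\dd s$. Let $\Pi$ be the projection on the block $c$. Taking $\beta=\dd B$ in \eqref{barrier} attaches a growing wire to $c$:
\begin{equation}\label{wire}
\dd U=U\,\dd B\,U-\dd B^*-\tfrac12(m+\kappa)(\Pi U+U\Pi)\,\dd s .
\end{equation}
For fixed $f,h$ with $f_c=h_c=0$, It\^o's formula gives
\begin{equation}\label{ito}
\dd\cE(f,h)=-\big(\tr A^f_{cc}\tr A^h_{cc}+\kappa\tr A^f_{cc}A^h_{cc}\big)\dd s-2\re\tr\big(\dd B\,U_{c\cdot}fU^*hU_{\cdot c}\big).
\end{equation}
Put $\mathfrak t=1-rr^*$ and $\theta=\tr\mathfrak t$. If $\kappa=-1$, the eigenvalues of $\mathfrak t$ are paired, so $\|\mathfrak t\|\le\theta/2$. Taking $f=h=1-\Pi$ shows that $\theta$ has drift at most $-\theta^2/2$, so $\theta\to0$. Applied to the wire alone, this shows that its reflection matrix, a bounded martingale, converges to a unitary matrix. The law of the limit is invariant under $Z\mapsto VZV^T$. Thus $s=\infty$ is a Haar closing of $c$.

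\begin{lemma}[Resistance bound]\label{resist}
Suppose $\|f\|_\infty^2\lesssim\cE_0(f)/m$ for all $f$. Then w.o.p.\ $|\Sigma_\tau(f,f)|\prec m^{-1/32}\cE_0(f)$ for all $\tau$ and $f$. The ports outside $\cC$ may have any finite dimension.
\end{lemma}

\begin{proof}
Let $(e_i)$ be an orthonormal basis for $\cE_0$. Then $\sum_ie_i(a)^2\lesssim1/m$, and hence
\begin{equation}\label{star}
\sum_i\|Ze_i\|_2^2\lesssim\frac{\|Z\|_2^2}m,\qquad \sum_i|\tr Ze_i|^2\lesssim\frac{\operatorname{rank}Z}m\|Z\|_2^2 .
\end{equation}
This remains true after the normalization at $c$. Stop when $|\Sigma_\tau|\le\cE_0/2$ fails. Before that, \eqref{Teq} gives $\theta\gtrsim m$ at each open port, and $\sum_c\Gamma_c(f)\le3\cE_0(f)$. We claim that
\begin{equation}\label{oneclosing}
|\E\Sigma_c(f,f)|+\E\sum_i\Sigma_c(f,e_i)^2\lesssim m^{-1/16}\Gamma_c(f).
\end{equation}

Close $c$ by the wire, keeping $f_c=0$. Write $\Gamma_s=\Gamma_c(f)$ and $A=A^f_{cc}$, so that $\|A\|_2^2\le\Gamma_s$. By \eqref{ito}, $C_a=\|U_{ac}\|_2^2$ has drift at most $-\theta C_a/2$ and quadratic variation rate $O(C_a^2)$. Also $\theta$ has drift at least $-\theta^2-\theta$ and quadratic variation rate $O(\min(\theta,\theta^2))$. For a large constant $K$, the process $V=\Gamma_s(K+\theta)^{-1/4}$ therefore has drift at most $-\theta V/8$.

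Put $s_0=m^{-3/4}$. Since $\E\Gamma_s$ decreases and $(K+\theta)^{1/4}\lesssim s_0^{-1/4}(1+s_0\theta)$, averaging over $[0,s_0]$ gives
\begin{equation}\label{decay}
\E\Gamma_{s_0}\lesssim s_0^{-1/4}V_0\lesssim m^{-1/16}\Gamma_0 .
\end{equation}
By \eqref{ito} with $h=1-\Pi$, the process $(\tr A)^2$ starts at $0$ and has drift at most $C\|A\|_2^2$. So $H_f=\int_0^{s_0}((\tr A)^2+\|A\|_2^2)\dd s$ has mean $O(s_0\Gamma_0)$. Deterministically $\sum_iH_{e_i}\lesssim ms_0$. The drift in \eqref{ito} on $[0,s_0]$ thus contributes $O(s_0+ms_0^2)\Gamma_0$ to \eqref{oneclosing}. By \eqref{star}, the martingale contributes $O(s_0\Gamma_0/m)$.

After time $s_0$, the network off $c$ changes by a matrix $E$ of rank at most $m$ and norm at most $2$. The form changes by $-2\re\tr hEfU^*-\tr hEfE^*$. By \eqref{hardy} and \eqref{star}, this contributes $O(\E\|Ef\|_2^2)=O(\E\Gamma_{s_0})$. Together with \eqref{decay}, this proves \eqref{oneclosing}.

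Summing \eqref{oneclosing} over $f=e_i$ gives $\E\|\Sigma_c\|\lesssim m^{-1/32}$, with the norm taken relative to $\cE_0$. A change of bounded rank in $\Phi$ changes $\cE'(f,h)$ by $O(\|f\|_\infty\|h\|_\infty)$, and so changes $\|\Sigma_c\|$ by $O(1/m)$. By (P3), $\|\Sigma_c\|\lesssim m^{-1/32}$ w.o.p. Now sum \eqref{oneclosing} over $c$, integrate in time, and apply (P1). The resulting bound shows that we never stop.
\end{proof}

\begin{lemma}[Closing a defect]\label{defect}
Let $B\subset I$, and let $\cE_{\rm out}$ be the form $\cE$ with all edges touching $B$ deleted. Suppose $\|f\|_\infty^2\lesssim\cE_{\rm out}(f)/m$ on $I\setminus B$. Then after $B$ is closed, w.o.p.\ $\cE'\ge\cE_{\rm out}/2$.
\end{lemma}

\begin{proof}
Close the ports of $B$ one after another by wires. The restriction $\widetilde U$ of $U$ to the complement of $B$ is a continuous martingale. So the form $\frac12\|[f,\widetilde U]\|_2^2$ equals $\cE_{\rm out}+Y+H$, where $Y$ is a martingale and $H$ is increasing.

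Expand $\dd B$ in elementary matrices $b$ of rank at most two, and put $Z=[f,U_{\cdot c}bU_{c\cdot}]$, restricted in the same way. The Brownian coordinate of $b$ contributes $\frac12\|Z\|_2^2\dd s$ to $\dd H(f)$. It enters $\dd Y(f,h)$ with coefficient $\re\tr Z^*[h,\widetilde U]$. Since $\operatorname{rank}Z\le4$, the bound \eqref{star} gives $\langle Y\rangle\le CH/m$ in an orthonormal basis for $\cE_{\rm out}$. Apply the second part of (P1) to $-Y$ with $\alpha=2m/C$. We get $Y+H\ge-C\Lambda^2/m$ w.o.p.
\end{proof}

\subsection{Regular networks}

Let $I\subset\Z^2$ have diameter at most $M^3$, and let $\cC$ be disjoint from a net. We count the points outside $I$ as part of $\cA_\tau$. With $(\delta,p)=(\delta_j,p_j)$, we call the network \emph{$j$-regular} if, for all $f$ supported in $I$ and all $a,b\in I$,
\[
|\cE_0(f)-\cL(f)|\lesssim\delta\cL(f),\qquad \sum_{a\in I}\|\Ao^f_a\|_2^2\lesssim m^{3/2}\delta^2\cL(f),\qquad \|U_{ab}\|^2\lesssim p .
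\]
For $Y$ with scalar part $y$ and traceless part $\mathring Y$, put $\|Y\|_*^2=\cL(y)+m^{3/2}\|\mathring Y\|_2^2$.

\begin{lemma}\label{regular}
For a $j$-regular network, the following hold w.o.p.\ at all times and for all open $a,b\in I$.
\begin{itemize}
\item[(i)] $|\Sigma_\tau(f,Y)|\le o(\delta_{j+1})\cL(f)^{1/2}\|Y\|_*$ for scalar $Y$, and for all $Y$ if $\delta_{j+1}<m^{-1/35}$. In particular $\|T-\Theta_{\cA_\tau}\|\lesssim\delta$ on $\cA_\tau\cap I$.
\item[(ii)] $\|U_{ab}(\tau)-U_{ab}(0)\|^2=o(p_{j+1})$.
\item[(iii)] If $j\ge J-1$, then $(T-\Theta_{\cA_\tau})_{ab}$ differs from its initial value by $o(m^{1/2}/g)$.
\end{itemize}
\end{lemma}

\begin{proof}
Lemma \ref{resist} applies. It gives $\|T-\Theta_{\cA_\tau}\|\lesssim\delta_1$, and it proves (i) when $\delta_{j+1}\ge m^{-1/35}$. For the rest, stop when (i) or (ii) fails with $o(\cdot)$ replaced by its argument.

\emph{The closing matrix.} We have $T_{ab}\lesssim\delta_1$. So each block is the sum of a matrix of norm at most $\delta_1^{1/4}$ and a matrix of rank $O(m\delta_1^{1/2})$. By (P2) and a covering argument in these low-dimensional subspaces, w.o.p.\ $\|r\Phi r\|\lesssim\delta_1^{1/4}$. In $X=\Phi(1+r\Phi)(1-(r\Phi)^2)^{-1}$, replace $(r\Phi)^2$ by its Hilbert--Schmidt projection on $\{\|\cdot\|\le1/2\}$. W.o.p.\ this changes nothing. The new $X$ is bounded and Lipschitz, and it has mean zero by phase invariance. By (P2),
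\begin{equation}\label{subg}
\tr XN\text{ is sub-Gaussian with variance }O(\|N\|_2^2/m)\text{ for every }N .
\end{equation}
The same covering argument gives $\|U_{ac}XU_{cb}\|\lesssim\delta_1^{1/4}=m^{-1/160}$ w.o.p.

If $j\ge2$, then $X-\Phi$ has norm $O(\sqrt p)$ and contains only terms of degree at least two in $\Phi$. Its cross terms with $\overline\Phi$ therefore have mean zero. We also have
\begin{equation}\label{haar}
\E\,\Phi_{ij}\overline\Phi_{kl}=\frac{\delta_{ik}\delta_{jl}+\kappa\delta_{il}\delta_{jk}}{m+\kappa}.
\end{equation}

\emph{Proof of (ii).} By \eqref{subg}, the martingale $U_{ab}$ has row variation rate $\lesssim\sum_cT_{cb}U_{ac}U_{ac}^*$. We have $\sum_cU_{ac}U_{ac}^*\le1$, $\Theta_{\cA_\tau}(c,b)\lesssim tm/g$, and $\sum_c(T-\Theta_{\cA_\tau})_{cb}^2\lesssim\delta^2$. Splitting the last entries at the level $\delta\sqrt p$ bounds the rate by $C(tm/g+\delta\sqrt p)$. Columns are treated in the same way. By (P1),
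\[
\|U_{ab}(\tau)-U_{ab}(0)\|^2\prec m/g+\delta\sqrt p+\min(p^2,m^{-1/80}).
\]
This proves (ii), since $\delta\le m^{-1/100}\sqrt p$.

\emph{Proof of (i).} Normalize $f$ and $y$ at $c$. By \eqref{Aclose},
\[
\Sigma_c(f,Y)=-2\re\tr XN-\tr BXAX^*,\qquad N=U_{c\cdot}fU^*YU_{\cdot c},\quad A=A^f_{cc},\quad B=U_{\cdot c}^*YU_{\cdot c}.
\]
For scalar $Y=y$ we have $B=(A^y_{cc})^T$. Put $\gamma=\min(1,m^{3/2}\delta^2)$. By \eqref{Teq} and the stopping rule,
\[
\sum_c\|A\|_2^2\lesssim\gamma\cL(f),\qquad \sum_c\|B\|_2^2\lesssim(\gamma+m^{-3/2})\|Y\|_*^2 .
\]
Here we used that moving $f_c$ to its minimizing value changes $\Ao^f_c$ by only $O(p\,m^{-1/2}|\tr A_{cc}^f|)$. Since $\tr A=0$, \eqref{haar} gives
\begin{equation}\label{mean}
\E\Sigma_c(f,Y)=-\frac{\kappa\tr BA^T}{m+\kappa}+O(p\|A\|_2\|B\|_2).
\end{equation}
So the drift of $\Sigma_\tau$ has norm $O(p+m^{-1/4}\delta)$. The means \eqref{mean} add at most the square of this bound to the variation rates.

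By (P2), the variance of $\Sigma_c(f,Y)$ is $\lesssim(\|N\|_2^2+\|A\|_2^2\|B\|_2^2)/m$. Summing over orthonormal bases, Lemma \ref{kernel}(i) and the bound $\|U_{ac}\|^2\lesssim p$ give
\begin{equation}\label{bases}
\sum_f\|U_{c\cdot}fZ\|_2^2\lesssim\frac pm\|Z\|_2^2,\qquad \sum_Y\|ZYU_{\cdot c}\|_2^2\lesssim\frac p{\sqrt m}\|Z\|_2^2 .
\end{equation}
Thus the centered terms have row and column variation rates $\lesssim pm^{-1/2}(m^{-1}+\gamma)$. By (P2) and \eqref{bases}, a jump has squared norm $\prec pm^{-3/2}+p^2+m^{-1/2}\delta^2$ w.o.p. Hence (P1) gives
\[
\|\Sigma_\tau\|^2\prec p^2+m^{-1/2}\delta^2+pm^{-1/2}(m^{-1}+\gamma).
\]
If $p=m^{1.01}/g$, the right side is $\lesssim m^{-0.49}/g+m^{-1/2}\delta^2$. Otherwise $\delta_{j+1}\ge m^{-1/80}\sqrt p$ and $\sqrt p\le m^{-0.016}$, because $\delta_{j+1}<m^{-1/35}$. In both cases (i) follows.

\emph{Proof of (iii).} By \eqref{haar}, closing $c$ changes $T_{ab}$ in mean by $T_{ac}T_{cb}+O(pT_{ac}/m)$. It changes $\Theta_{ab}$ by $\Theta_{ac}\Theta_{cb}/(1-\Theta_{cc})$. The difference therefore has drift $O(\delta\sqrt p+p/m)$. Its jumps are $O(p^{3/2})$, and by \eqref{subg} its variation rate is $O(p^2/m^2)$. Since $\delta\sqrt p=m^{0.305}/g$, (P1) proves (iii).
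\end{proof}

\section{Locality estimates}\label{sec:loc}

\subsection{Changing the box}

Let $Z$ equal $Z^{k+1}$, $Z^k$ or $0$ on prescribed sets of sites, with support of diameter at most $e^{W^{D+1}}$. Then
\begin{equation}\label{wegner}
\mathbb P(\|G[Z]\|>\omega)\le\omega^{-1/3}.
\end{equation}
This is Kolmogorov's classical argument. For a unit vector $e$ and $0<z<1$, the function $F=\langle e,(1+zZU_0)(1-zZU_0)^{-1}e\rangle$ has positive real part. By \eqref{meanvalue}, $\E F^{1/2}=1$, so $\E|F|^{1/2}\le\sqrt2$. Now polarize, sum over the entries in the support, and let $z\to1$.

By \eqref{resolvent} and \eqref{wegner}, a row of $G$ satisfying Definition \ref{class}(a) changes by at most $2\omega\e_k$ when $Z$ is changed beyond distance $RM^k$ from it. So the properties in Definition \ref{class} pass to larger boxes. Up to negligible errors, the corresponding rows of $U$ have range $2R$.

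We also use the following \emph{ring argument}. Let $B$ be a ball of sites, surrounded by a ring of width $R$, and let $F$ lie outside the ring. Suppose that the rows of $G\mathbf 1_F$ in the ring have norm at most $\e'$, where $\e'\ge\e_0$. Then w.o.p.\ $\|\mathbf 1_BG\mathbf 1_F\|_2\le\omega^C\e'$. To see this, apply \eqref{resolvent} to $Z\mathbf 1_B$ and $Z$. The columns of $\mathbf 1_BG[Z\mathbf 1_B]$ decay like $\omega^Ce^{-\dist(\cdot,B)/2W}$, so only the ring contributes.

\begin{lemma}[Gluing]\label{glue}
If all labels within $100R$ of $I$ have class $j\ge1$, then w.o.p.\ the network is $j$-regular on $I$. Moreover $\cD=\cE-\cL$ satisfies $|\cD(f,h)|^2\lesssim\delta_j^2\cL(f)\cL(h)$. For this last bound, class $j$ is not needed inside a ball $B$, provided that $f$ is constant within $200R$ of $B$.
\end{lemma}

\begin{proof}
Take a smooth partition of unity $(\psi_i)$ at scale $R$. Let $\cL_i(f)$ be the part of the minimum in \eqref{ref} that comes from the ball of radius $40R$ around the $i$-th center. Let $f_i$ be the mean of the minimizer $v$ on this ball. By the Poincar\'e inequality, $\cL(\psi(f-f_i))\lesssim\cL_i(f)$ for cutoffs $\psi$ at scale $R$ in the ball. For neighbors, $g|f_i-f_{i'}|^2\lesssim\cL_i(f)+\cL_{i'}(f)$.

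Put $\mathcal J_{ii'}=\cD(\psi_i,\psi_{i'}f)-\cD(\psi_{i'},\psi_if)$. This is antisymmetric, and it does not change when a constant is added to $f$. Since $\cD$ vanishes on constants,
\[
\cD(h,f)=\sum_i\cD(\psi_i(h-h_i),f)+\frac12\sum_{i,i'}(h_i-h_{i'})\mathcal J_{ii'} .
\]
As $\cD$ has range $2R$, we may replace $f$ in each term by a cutoff of $f-f_i$. Definition \ref{class}(b), the bound $\cL(\psi_i)\lesssim g$ and the Cauchy--Schwarz inequality then bound $\cD$. The bound on $\Ao^f$ follows from the same replacement. If $f$ is constant near $B$, the ring argument shows that the edges touching $B$ do not contribute, so we can discard them.
\end{proof}

\begin{lemma}\label{means}
Suppose class $j\ge1$ has probability at least $1-e^{-\Lambda/2}$ at level $k$. Let $F=F_0(\cdot/\rho)$, where $F_0$ is a fixed smooth function supported in the unit disc, $\int|\nabla F_0|^2=1$, and $M^{1/10}\le\rho\le M^2$. Then
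\[
\E\cE(F)=g_k+O(M^{-1/20}),\qquad \E\sum_a\|\Ao^F_a\|_2^2=\chi_k+O(M^{-1/20}).
\]
In particular $|g_k-g_{k-1}|\lesssim\delta_jg_{k-1}$ and $\chi_k\lesssim m^{3/2}\delta_j^2g_{k-1}$.
\end{lemma}

\begin{proof}
Linearize $F$ within $2R$ of each port. Each sum becomes $\sum_a\nabla F(a)\cdot\sigma(a)\nabla F(a)$ for a stationary symmetric tensor $\sigma$. By rotation invariance $\E\sigma$ is scalar, and it is given by \eqref{gk}. The last two bounds follow from Lemma \ref{glue}.
\end{proof}

\subsection{Propagation of locality}

\begin{lemma}[Tail bound]\label{tail}
Put $y_0=M\ell W^2e^{\vt^{2.8}}$ and $e(y)=\min(e^{y/y_0},\zeta^{-2})$, where $0<\zeta<1$. Consider a $1$-regular network with $T_{ab}\le\zeta^2/\omega$ for $|a-b|\ge10R$. Then for each $K$, w.o.p.\ $\sum_{b\in I}T_{ab}\,e(|a-b|)\le3$ for all $\tau\le K\Lambda$ and all open $a\in I$.
\end{lemma}

\begin{proof}
Let $\rho=M\ell W$ and $q=\sqrt\vt$, and put
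\[
w(y)=\big(1+\tfrac y{q\rho}\big)^qe(y),\qquad \widetilde w(y)=\min\big(2,1+\tfrac y{q\rho}\big)^qe(y).
\]
Then $w(x+y)\le w(x)\widetilde w(y)$ for $y\le x$. Let $T_w$ have entries $T_{ab}w(|a-b|)$ for open $a,b\in I$, and put $\mathcal W=\|T_w\|_2^2$. Initially $\mathcal W\le M^8$. By \eqref{subg}, closing $c$ raises $T_{ab}^2$ in mean by at most $C(T_{ab}T_{ac}T_{cb}+T_{ac}^2T_{cb}^2)$. So $\mathcal W$ has drift $\lesssim(1+\|T_{\widetilde w}\|^2)\mathcal W$.

We claim that $\|T_{\widetilde w}\|\lesssim1$ as long as $\mathcal W\le\exp(\vt^{3.3})$. We split the entries by distance.
\begin{itemize}
\item Distances up to $\rho$ contribute at most $e^2$.
\item Let $\phi$ be a Gaussian kernel of width $\rho$ with $\phi(0)=1$. Entrywise multiplication by $1-\phi$ has norm at most $2$. By Lemmas \ref{regular}(i) and \ref{kernel}(ii), the nonnegative matrix $(1-\phi)T$ has norm $O(\delta_1)$. So distances in $[\rho,y_0]$ contribute $O(2^q\delta_1)=o(1)$.
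\item Beyond $y_0$ we have $\widetilde w/w\le\exp(-\vt^{3.3})$. So these entries have negligible Hilbert--Schmidt norm.
\end{itemize}
This proves the claim. Hence $e^{-C\tau}\mathcal W$, stopped at this threshold, is a supermartingale. Since $\Lambda\ll\vt^{3.3}$, w.o.p.\ the threshold is not reached. Distances beyond $y_0$ are then negligible in the row sum, and the others contribute at most $e$.
\end{proof}

\section{Proof of Lemma \ref{step}}\label{sec:step}

Let $k\ge1$; the first level is treated at the end. By Lemma \ref{means}, we may use $g=g_k$ in the reference form. We work in the network of level $k$ in $Q=Q_{k+1}(x)$. Let $I$ be the ball of radius $500RM$ around $Mx$, and let $\cC=I\setminus\cN$. Once Step 2 is proved, the closings outside $I$ have a negligible effect on properties (b)--(d).

\medskip\noindent\textbf{Step 1: Barriers.} Each new label has $\gtrsim M^{3/2}$ candidates, each accepted with probability $1/M$. So w.o.p.\ every selection in $I$ succeeds. After the barriers are attached, the restriction of $U$ to $\cN\cap I$ is negligible.

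The barriers are far apart, so we can study them separately. Let $p=p_{\max(j,j_0)}$, or $p=p_J$ if $j=0$. For the barrier at $a$, normalize $f_a=0$. Then \eqref{barrier} gives $(A^f)'=KA^fK^*$ with $K=(1-\beta^*\beta)^{1/2}(1-U\beta)^{-1}$. Here $K-1=U_{\cdot a}\beta+O(p)$ is supported in the column $a$. By \eqref{bases}, the form $\tr YA^f$ changes by $O(\sqrt m\,p)\cL(f)^{1/2}\|Y\|_*$, which is smaller than the corresponding $\delta$. The off-diagonal $T$-variables change by $O(p^2)$. So the bounds in Definition \ref{class} persist up to constant factors, with range $5R$ and a factor $\omega^C$ in (a). Lemma \ref{glue} still applies.

\medskip\noindent\textbf{Step 2: Property (a).} Consider a ball $I'$ of labels of radius $RM/5$, centered at a point of $M\Z^2$, near which class $1$ holds. Close only $I'\setminus\cN$. Apply Lemma \ref{tail} with $\zeta=\omega^C\e_k$. Let $y$ be a site within $M^{k+1}$ of the center, and let $F$ be the set of sites at distance at least $RM^{k+1}/10$ from $y$.

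Let $v_c$ and $v'_c$ be the amplitudes from the port $c$ to $y$ and to $F$. By \eqref{resolvent}, closing $c$ adds $v_cXU_{cb}$ to $v_b$, and it adds $\pm v_cX(v'_c)^T$ to $G_{yF}$. By \eqref{subg} and Lemma \ref{tail}, the mean of $\sum_{c\in I'}\|v_c\|_2^2\,e(\dist(c,y))$ grows at a bounded exponential rate. Here distances are in units of $M^k$. This sum starts below $\omega^C$. So it stays below $\omega^{C+2}$, except with probability $1/\omega$, which allows a union bound over $y$. The same holds for $v'$ and $F$.

Since $RM\gg y_0W^{5D}$, we have $e(\dist(c,y))\,e(\dist(c,F))\ge\zeta^{-2}$. Hence $\|G_{yF}\|_2\le\omega^{C'}\e_k$ when all closings are done. Passing to level $k+1$ outside $I'$ costs one more factor $3\omega$.

If $j\ge1$, this covers all relevant sites $y$. If $j=0$, it covers those at distance at least $RM^{k+1}/4$ from the defect, and the ring argument covers the rest. This proves (a).

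\medskip\noindent\textbf{Step 3: The case $j\ge1$.} The network is $j$-regular on $I$. Lemma \ref{regular}(ii) gives (c). Lemmas \ref{regular}(iii) and \ref{kernel}(ii) give (d).

For (b), take $f$ supported in $B(x,50R)$ with $\cL(f)=1$. Let $H$ be the minimizer for $\cL_\cN(f^\sharp)$, and let $q=\cL_\cN f^\sharp$, so that $\|q\|^2\lesssim m$. Both $H$ and $q$ are negligible beyond distance $60RM$ from $Mx$. Put $\cD=\cE_0-\cL$. By \eqref{Teq} and Lemmas \ref{regular}(i) and \ref{kernel}(iii), the new energy of $f$ is
\[
1+\cD(H)+O(\delta_j^2+tm/g)+o(\delta_{j+1}).
\]
Up to a constant, $H=\sum_{a\in\cN}q_a(m^{-1}\mathbf 1_a-g^{-1}\mathfrak a(\cdot-a))$. Smoothing each singularity at the scale $M^{1/3}$ gives
\[
H=\sum_aq_a(m^{-1}\mathbf 1_a+N_a)+H_0 .
\]
Here $N_a$ is supported within $M^{1/3}$ of $a$, and $\cL(N_a)\lesssim t/g$. The smooth part satisfies $|\nabla^iH_0|\le M^{o(1)}(M^{1/3}+\dist(\cdot,\cN))^{-i}$ for $i=1,2$. Its energy within $2M^{1/3}$ of $a$ is $\lesssim q_a^2/g+M^{-1}$.

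As $U_{aa}$ is negligible, $|\cD(\mathbf 1_a)|\lesssim tm^2/g$. The local bounds in the proof of Lemma \ref{glue} now give
\[
|\cD(H)-\cD(H_0)|\lesssim tm/g+\delta_j\sqrt{tm/g}.
\]
As in Lemma \ref{means}, $\cD(H_0)=\sum_b\nabla H_0\cdot(\sigma(b)-g_k)\nabla H_0+O(M^{-1/4})$. We may compute $\sigma$ before the barriers are attached, since $\nabla H_0$ is small near them. This field has mean $g_k$, is bounded by $M^{o(1)}$, and has range of dependence $3000R$. By Hoeffding's inequality, its averages over squares of side $M^{1/10}$ are $g_k+O(M^{-1/20})$ w.o.p. Since $\nabla H_0$ is almost constant on such squares, $|\cD(H_0)|\le M^{-1/30}$. This proves the first bound in (b).

The second bound is trivial if $\delta_{j+1}\ge m^{-1/35}$, because $\sum_a\|\Ao^f_a\|_2^2\le2\cE(f)$. Otherwise use the second identity in \eqref{Teq}. The self-energy is controlled by Lemma \ref{regular}(i). We have $\cL(\hat f-H)\lesssim\delta_j^2$, so $\hat f-H$ contributes $O(m^{3/2}\delta_j^4)$. Finally, at time $0$ the block $\Ao^H_a$ does not depend on $H(a)$, and $H$ oscillates by $O(t|q_a|/g+M^{-1/2})$ on the rest of $B(a,10R)$. So $\sum_{a\in\cN}\|\Ao^H_a\|_2^2\lesssim(tm/g)^2$. This proves (b).

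\medskip\noindent\textbf{Step 4: The case $j=0$.} We may assume that some label in the exceptional ball is not of class $j_0$, since otherwise Step 3 applies. Then $\cN$ is at distance $\gtrsim M^{1/2}$ from the ball. Only the first bound in (b) needs proof. Let $B$ be a square of side $O(R)$ containing the $200R$-neighborhood of the ball.

Consider a square $B'$ of side $\asymp\ell$ outside $B$. On it $\Theta_{\Z^2}(a,b)\gtrsim\ell^{-2}$, while the rows of $T-\Theta_{\Z^2}$ have $\ell^1$ norm $O(\delta_J\ell)=o(1)$. Hence the edges inside $B'$ have energy $\gtrsim m\sum_{B'}(h-h_{B'})^2$, where $h_{B'}$ is the mean. Cover the complement of $B$ by overlapping squares of this kind, interpolate their means, and extend the result into $B$ by an $H^1$ extension operator. Using it as $v$ in \eqref{ref} shows that each $h$ on $I\setminus B$ has an extension $\widetilde h$ with
\begin{equation}\label{extension}
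\cL(\widetilde h)\lesssim\cE_{\rm out}(h).
\end{equation}
Close $B$ first. By \eqref{extension}, Lemma \ref{defect} applies, so $\cE'\ge\cE_{\rm out}/2$. By the ring argument and \eqref{hardy}, the rows at distance at least $R^2/2$ from $B$ change negligibly. Lemma \ref{resist} now applies to $\cE'$. It shows that the final form is $(1+o(\delta_1))\cE'_\cN$.

Take $H$ as in Step 3. Near $B$ its gradient is at most $M^{-1/2+o(1)}$. So we can make it constant within $R^2$ of $B$ by a modification of energy at most $M^{-1/2}$. Call the result $H'$. By Lemma \ref{glue}, $\cE'(H')=1+O(\delta_J)$. If $h$ vanishes on $\cN$, then $\cL(H,\widetilde h)=0$. So Lemma \ref{glue} and \eqref{extension} give
\[
|\cE'(H',h)|\le|\cD(H',\widetilde h)|+|\cL(H'-H,\widetilde h)|\lesssim\delta_J\,\cE'(h)^{1/2}.
\]
Therefore $\cE'_\cN(f^\sharp)=1+O(\delta_J)$, which proves class $1$.

\medskip\noindent\textbf{Step 5: The first level.} Here $\cE_0=m(1-P)$, all $\Ao^f_a$ vanish, and $\cN=M\Z^2$. We use $\cE_0$ itself as the reference form, with $j=j_0-1$. Lemmas \ref{regular} and \ref{tail} use only three properties of the reference form: Lemma \ref{kernel}(i), the bound $\Theta_\cA(a,b)\le\Lambda^{-C}p_{j+1}$, and the fact that the rows of $\Theta_\cA$ have second moments at most $\delta_1(M\ell W)^2$.

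The first property holds because $\cE_0\asymp\cL$. For the other two, note that $\Theta_\cA(a,\cdot)$ is now the law of the $P$-walk at its first return to $\cA$. By the gap in Lemma \ref{kernel}(ii), the return time has an exponential tail on the scale $tM^2$. So the second moments are $\prec M^2W^2$, and
\[
\Theta_\cA(a,b)\lesssim\max P+\int\frac{\widehat P^2}{1-\widehat P+M^{-3}}\lesssim\frac1W .
\]
Thus (a), (c) and the bound on $\Ao$ follow as above. It remains to compare $(\cE_0)_\cN$ with $\cL$. Its inverse has the symbol
\[
\frac1{mM^2}\sum_{n\in(\Z/M\Z)^2}\Big(1+\widehat P+\frac{\widehat P^2}{1-\widehat P}\Big)\Big(\frac{\xi+2\pi n}M\Big)=\Big(\frac1m+\frac1{g_0\lambda(\xi)}\Big)\big(1+O(t/W)\big).
\]
The singular part comes from $n=0$, and the other terms are bounded as in the previous display. Since $t/W\ll\delta_{j_0}$, this proves (b). \qed

\section{Proof of Lemma \ref{renorm}}\label{sec:ren}

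Let $g=g_k$, $\delta=m^{-1/5}g^{-1/2}$ and $p=m^{1.01}/g$. Take $F$ as in Lemma \ref{means} with $\rho=M^{11/10}$. Let $I=B(0,100\rho)$, $I_0=B(0,10\rho)$ and $\cC=I\setminus\cN$. Except with negligible probability, all labels near $I$ have class $J$, and Lemma \ref{regular} applies. We stop all processes when one of these estimates fails. The barriers affect only a fraction $M^{-2+o(1)}$ of the ports, so they do not change the sums in Lemma \ref{means} to the stated accuracy.

Write $A=A^F$ and
\[
N_{ab}=\|A_{ab}\|_2^2,\qquad \mathcal X=\sum_{a\in\cA_\tau\cap I}\|\Ao_a\|_2^2\lesssim m^{1.1}.
\]

\medskip\noindent\textbf{Step 1: Reduction to $N$.} The function $F$ is almost harmonic: $\|\cL F\|\lesssim g/\rho$, while $\cL\gtrsim mM^{-2}$ on functions vanishing on $\cN$. So \eqref{Teq} and Lemma \ref{regular}(i) give
\begin{equation}\label{second}
\cE_\tau(F)=\cE_0(F)+\Sigma_\tau(F,F)+O(\delta^2g),\qquad \frac1m\sum_a(\tr A_{aa})^2\lesssim\delta^2g=m^{-2/5}.
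\end{equation}
In particular $\|A\|_2^2=2g(1+O(\delta))$. By \eqref{mean}, and by Lemma \ref{means} at both levels,
\begin{equation}\label{gdiff}
g_{k+1}-g_k=-\frac\kappa m\,\E\int\sum_{c\in\cC_\tau}\|\Ao_c\|_2^2\,\dd\tau+o(1).
\end{equation}

We compute the drift of $\mathcal X$ from \eqref{Aclose} and \eqref{haar}. Closing $c$ removes the term $\|\Ao_c\|_2^2$. The terms $U_{ac}XA_{ca}+\text{h.c.}$ add $2T_{ac}N_{ca}+O(pN_{ca}/m)$ to $\|\Ao_a\|_2^2$ in mean.

For the last term of \eqref{Aclose}, put $E_c=\E XA_{cc}X^*$. Then $\|E_c\|_2\lesssim m^{-1/2}|\tr A_{cc}|+m^{-1}\|A_{cc}\|_2$. By unitarity and \eqref{second}, the pairing of this term with $\Ao_a$, summed over $a$ and $c$, is $\lesssim\mathcal X^{1/2}(\sum_c\|E_c\|_2^2)^{1/2}\lesssim m^{0.35}$. Its remaining contributions are $O(p\|A\|_2m^{0.55})=o(1)$. So
\[
\text{drift of }\mathcal X=-\sum_{c\in\cC_\tau}\|\Ao_c\|_2^2+2\mathcal P_\tau+O(m^{1/2}),\qquad \mathcal P_\tau:=\sum_{c\in\cC_\tau}\ \sum_{a\in\cA_\tau\cap I,\,a\ne c}T_{ac}N_{ca}.
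\]
The initial and final means of $\mathcal X$ are $\chi_k+o(1)$ and $\chi_{k+1}+o(1)$. In view of \eqref{gdiff}, it remains to prove
\begin{equation}\label{goal}
\E\int\mathcal P_\tau\,\dd\tau=(1+o(1))\frac{mt}{2\pi}.
\end{equation}

\medskip\noindent\textbf{Step 2: The equation for $N$.} We call $\sum_bN_{ab}=\Gamma_a(F)$ the mass of row $a$. Let $\psi$ be a smooth cutoff that equals $1$ on $B(0,2\rho)$ and $0$ outside $I_0$. The rows outside $I_0$ have total mass at most $\cE_\tau(\psi,F^2)\lesssim\delta g$, so we can ignore them.

By \eqref{Aclose} and \eqref{haar}, closing $c$ adds $T_{ac}N_{cb}+N_{ac}T_{cb}$ to $N_{ab}$ in mean, up to errors of two kinds. We test them against a kernel $|\phi_{ab}|\le1$. The exchange term in \eqref{haar} and the difference $X-\Phi$ contribute $O(1/m)\|A\|_2^2$, because $\sum_aU_{ac}^*U_{ac}\le1$. The terms containing $A_{cc}$ contribute $O(\|A\|_2m^{0.55})$, by unitarity and the Cauchy--Schwarz inequality. Including the removal of row and column $c$, we find
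\begin{equation}\label{Neq}
\text{drift of }\sum_{a,b}\phi_{ab}N_{ab}=\sum_{c\in\cC_\tau}\sum_b\big[((T-1)\phi)_{cb}+(\phi(T-1))_{bc}\big]N_{cb}+O(g/m).
\end{equation}

\medskip\noindent\textbf{Step 3: The kernel $T$.} Let $\tau\le\tau_1:=2t-\frac12\log m$. Put $\eta=e^{-\tau}$, $\ell_\tau=\ell e^{\tau/2}$ and $\Theta^\tau=m(g\Delta+m\eta)^{-1}$. The set $\cC_\tau$ is a Bernoulli subset of $\cC$ with density $\eta$.

Relative to $g\Delta+m\eta$, each term $m\mathbf 1_a$ has norm $O(tm/g)$. By \eqref{sob}, $m\mathbf 1_\cN$ has relative norm $O(m^{-1/2})$. So (P1) shows that $m(\mathbf 1_{\cA_\tau}-\eta)\mathbf 1_I$ has relative norm $O(m^{-1/2})$ w.o.p. By Lemma \ref{kernel}(ii), the potential outside $I$ does not affect the rows in $I_0$. Therefore
\begin{equation}\label{Theta}
\Theta_{\cA_\tau}(a,b)=\Theta^\tau(a,b)+O(tm^{1/2}/g),\qquad a\in I_0 .
\end{equation}
There are $\prec g/m$ open ports within $\Lambda\ell_\tau$ of $a$. Sum over them, using \eqref{Theta}, the bound $\|T-\Theta_{\cA_\tau}\|\lesssim\delta$, and Bernstein's inequality. We get, w.o.p.\ and uniformly in $\xi$,
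\begin{equation}\label{rows}
\sum_{b\in\cC_\tau}T_{ab}e^{\ii\xi\cdot(b-a)}=\frac1{1+y_\tau}+O(m^{-1/3}),\qquad y_\tau=\ell_\tau^2\lambda(\xi).
\end{equation}
The case $\xi=0$ of the truncated sum shows that all the remaining blocks have total weight $O(m^{-1/3})$. This justifies the truncation.

\medskip\noindent\textbf{Step 4: The main term.} By \eqref{Neq} with $\phi_{ab}=\mathbf 1_{a\in\cN}$, the rows in $\cN$ have mean mass $\prec m^{-1/3}g$ up to time $\tau_1$. Put $\widehat N_\tau(\xi)=\E\sum_{a,b}e^{\ii\xi\cdot(a-b)}N_{ab}$. By \eqref{Neq} and \eqref{rows}, its time derivative is $-2y_\tau(1+y_\tau)^{-1}\widehat N_\tau+O(m^{-1/4}g)$. Since $\dot y_\tau=y_\tau$, we obtain
\begin{equation}\label{Nhat}
\widehat N_\tau(\xi)=\widehat N_0(\xi)\Big(\frac{1+y_0}{1+y_\tau}\Big)^2+O(m^{-1/5}g),
\end{equation}
where now $y_0=\ell^2\lambda(\xi)$. We have $|\widehat N_0|\lesssim g$. Since $A$ initially has range $O(R)$, we also have $\widehat N_0(\xi)=(2+o(1))g$ for $|\xi|\le R^{-2}$. Testing \eqref{Nhat} against a Gaussian kernel gives, for $d\ge1$,
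\begin{equation}\label{closepairs}
\E\sum_{|a-b|\le d}N_{ab}\lesssim\big((d/\ell_\tau)^2+e^{-2\tau}+m^{-1/5}\big)g .
\end{equation}

By Definition \ref{class}(d), Lemma \ref{regular}(iii) and \eqref{Theta}, for $a\ne c$ we have
\[
T_{ac}=\Theta^\tau(a,c)+O(tm^{1/2}/g)+O(\vt^{3/2}m/g)\mathbf 1_{|a-c|\le2W\ell}.
\]
For $\tau\le10\vt$ this gives $\E\mathcal P_\tau\lesssim\vt^{3/2}m$. These times contribute $o(mt)$. For $10\vt\le\tau\le\tau_1$, the bound \eqref{closepairs} removes the last term, and
\[
\E\mathcal P_\tau=\frac mg\int_{[-\pi,\pi]^2}\frac{\ell_\tau^2\,\widehat N_\tau(\xi)}{1+y_\tau}\frac{\dd\xi}{(2\pi)^2}+o(m).
\]
By \eqref{Nhat}, this is $O(m)$ throughout. For $\tau\ge10\log R=o(t)$, it equals
\[
(1+o(1))\,\frac mg\cdot2g\cdot\frac1{4\pi}\int_0^\infty\frac{\dd y}{(1+y)^3}=(1+o(1))\frac m{4\pi}.
\]
Since $\tau_1=(2+o(1))t$, the interval $[0,\tau_1]$ gives the right side of \eqref{goal}.

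\medskip\noindent\textbf{Step 5: Late times.} For $\tau\ge\tau_1$, w.o.p.\ each ball of radius $M$ contains $\prec m^{1/2}$ open ports. As in Step 3, a row of $T$ in $I_0$ has weight $1-O(m^{-1/3})$ within distance $\Lambda M\ell$.

Take $\phi_{ab}=\mathbf 1_{|a-b|\le M}$ in \eqref{Neq}. Then $T\phi\prec pm^{1/2}$. By \eqref{closepairs} at time $\tau_1$, these close pairs keep a mean mass $\prec m^{-1/5}g$. As $T_{ac}\lesssim p$, they contribute $o(m)$ to \eqref{goal}.

For all other pairs, Lemmas \ref{kernel}(ii) and \ref{regular}(iii) give $T_{ac}\lesssim\vt m/g$. After time $\tau_1+C\vt$, each ball of radius $\Lambda M\ell$ contains $\prec1$ ports of $\cC_\tau$, so $T\mathbf 1_{\cC_\tau}\le1/2$ on $I_0$. By \eqref{Neq} with $\phi_{ab}=\mathbf 1_{a\in\cC}$, the mass of the rows in $\cC_\tau$ then decays at rate $1/2$, up to a source $O(m^{-1/3}g)$. Its time integral from $\tau_1$ therefore has mean $O(\vt g)$. So these pairs contribute $O(\vt^2m)=o(mt)$. This proves \eqref{goal}. \qed

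\section{Proof of Theorem \ref{main}}\label{sec:final}

Choose $k$ with $M\le L/M^k<M^2$. By Theorem \ref{flow}, $g:=g_{k-1}=(1+o(1))(g_0-\kappa\pi^{-1}\log L)$. With probability $1-o(1)$, all ports of level $k$ within distance $5L$ of the origin have class $J$. In this section, radii refer to sites.

Write $\mathcal G=2\pi\sg(L)/\log2$ for the conductance, and put $\mathcal G_*=2\pi g/\log2$. Since $M\gg\ell$, the $\cL$-capacity of an annulus with radii $L_1<L_2$ comparable to $L$ is $(2\pi g+o(g))/\log(L_2/L_1)$, for a fixed ratio $L_2/L_1$.

We need one monotonicity property. Consider a network whose channels are split into two terminals. Let $r$ be the reflection at the first terminal, and let $s$ be the transmission from it to the second. Attach to the first terminal a lossless device with reflection $Z$. The conductance from the free channels of this device to the second terminal is
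\begin{equation}\label{mono}
\tr\big[s(1-Zr)^{-1}(1-ZZ^*)(1-r^*Z^*)^{-1}s^*\big]\le\re\tr\big[s(1+Zr)(1-Zr)^{-1}s^*\big],
\end{equation}
because $1-ZZ^*\le1-Zrr^*Z^*$. The right side is pluriharmonic in $Z$, and at $Z=0$ it equals the original conductance. So if the law of $Z$ has the mean value property at $0$, attaching the device does not increase the mean conductance. For integrability, replace $Z$ by $zZ$, let $z\uparrow1$, and use Fatou's lemma.

\medskip\noindent\emph{Lower bound.} Take the network of level $k$ in $\{|y|\le4L\}$ and close all its ports in $\mathbb A$. Let $\mathcal G'$ be the conductance from the inner ports to all other channels. By Lemmas \ref{glue} and \ref{resist} and \eqref{Teq}, $\mathcal G'=(1+o(1))\mathcal G_*$ with probability $1-o(1)$.

This network is $S$ with two devices attached. Their reflections are the restrictions $Z_{\rm in}$ and $Z_{\rm out}$ of $Z^k$. By \eqref{fresh}, the identity \eqref{meanvalue} for $Z_{\rm in}$ remains true when we also condition on $\Phi|_{\mathbb A}$. Moreover, the inner matrices $\Phi_y$ are independent of $(\Phi|_{\mathbb A},Z_{\rm out})$. So $Z_{\rm in}$ has the mean value property at $0$ given this pair. In the same way, $Z_{\rm out}$ has it given $\Phi|_{\mathbb A}$. Applying \eqref{mono} twice gives
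\[
\E\big[\mathcal G'\,\big|\,\Phi|_{\mathbb A}\big]\le\mathcal G .
\]
Hence $\mathcal G\ge(1-o(1))\mathcal G_*$ with probability $1-o(1)$.

\medskip\noindent\emph{Upper bound.} Fix a small $\e'>0$. Take the network of level $k$ in $\mathbb A$, and close only the ports with $(1+\e')L<|y|\le(2-\e')L$. Regard all channels on the inner side as one block, and all channels on the outer side as the exterior. By the last part of Lemma \ref{glue} and by Lemma \ref{resist}, the conductance between these two terminals is at most $(1+C\e')\mathcal G_*$ on an event $\Omega$ of probability $1-o(1)$.

The remaining closings are independent Haar closings inside the two terminals, and performing them produces $S$. So \eqref{mono} gives $\E[\mathcal G\mathbf 1_\Omega]\le(1+C\e')\mathcal G_*$. Since $\e'$ is arbitrary, this bound and the lower bound imply that $\mathcal G/\mathcal G_*\to1$ in probability. \qed

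\end{document}
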